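\documentclass{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sm}{Sm}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\title{Dieudonn\'e theory for noncommutative infinitesimal group schemes}
\author{Claude}
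\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kothari and Mundinger classified commutative $n$-smooth group schemes over an arbitrary $\Fp$-algebra by Dieudonn\'e modules. We remove the commutativity hypothesis. All $n$-smooth group schemes are classified by Dieudonn\'e--Lie algebras, a common generalization of restricted Lie algebras and Dieudonn\'e modules in which $F$ and $V$ are supplemented by $n$ brackets. Over a perfect field, the same functor classifies every finite group scheme of height at most $n$. We also give structure equations for $n$-smooth group schemes, and with them a chart of their moduli stack.
\end{abstract}

\maketitle

\section{Introduction}

This article extends the Dieudonn\'e theory of $n$-smooth group schemes to groups which are not commutative. The extension holds over every $\Fp$-algebra, and over a perfect field it covers all infinitesimal group schemes.

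Two classical theories describe infinitesimal groups in characteristic $p$ by algebraic data. Restricted Lie algebras classify finite locally free groups of height one, commutative or not \cite[Expos\'e VII$_A$, \S7]{SGA3}. Dieudonn\'e modules allow any height but require commutativity. On the commutative side, Kothari and Mundinger \cite{KM24} proved Drinfeld's conjecture that $G\mapsto\Hom(G^\vee,W_n)$ identifies commutative $n$-smooth groups with $n$-cosmooth Dieudonn\'e modules. They have since classified all fiberwise connected commutative finite locally free groups by complexes of Cartier modules \cite{KM26}. Madapusi and Mondal \cite{MM25} classified commutative finite locally free $p$-groups over $p$-adic bases by $F$-gauges. For noncommutative groups of larger height, work going back to Dieudonn\'e provides bases of divided powers \cite{Swe67} and a noncommutative form of the Witt vectors \cite{Dit72,New74,GLM92}. Hazewinkel \cite[\S2.1]{Haz04} asks how far curves, with their natural operations, remain classifying outside the commutative case. Partition Lie algebras \cite{BM19} give a homotopical Lie theory for formal moduli problems. The objects we use are of a more elementary kind: sets with operations.

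Fix a prime $p$, a commutative $\Fp$-algebra $R$ and an integer $n\geq1$.

\begin{definition}
For $\lambda=(\lambda_1,\dots,\lambda_r)$ with $1\leq\lambda_a\leq n$, put
\[A_\lambda=R[t_1,\dots,t_r]/(t_1^{p^{\lambda_1}},\dots,t_r^{p^{\lambda_r}}).\]
An $R$-group scheme is \emph{truncated of type $\lambda$} if it is isomorphic to $\Spec A_\lambda$ as a pointed scheme. It is \emph{$n$-smooth} if it is truncated of type $(n,\dots,n)$ Zariski locally on $\Spec R$.
\end{definition}

The axioms of a restricted Lie algebra are the identities satisfied by commutators and $p$th powers in associative algebras. We make the same definition with Witt vectors in place of elements. There is a distinguished series (Proposition \ref{prop:normal})
\[E(x;t)=\sum_{k<p^n}Z_k(x)t^k,\qquad Z_k\in\Fp\langle x_0,\dots,x_{n-1}\rangle,\quad Z_0=1,\quad Z_{p^i}=x_i,\]
which is the Artin--Hasse exponential of a Witt vector when the $x_i$ commute. Over an associative $R$-algebra $H$, every truncated power series with constant term $1$ is uniquely an ordered product $\prod_\alpha E(x_\alpha;t^\alpha)$, where $t^\alpha$ runs over the monomials which are not $p$th powers (Lemma \ref{lem:factor}). We call the vector $x_\alpha$ the \emph{component} at $t^\alpha$. The sets $H^1,\dots,H^n$ then carry the constants $0$ and the following operations.
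\begin{itemize}
\item For $c\in R$ and $0\leq l<j$ such that $i+l\geq j$ or $c^{p^i}=0$, the map $V^l[c]\colon H^i\to H^j$ sends $x$ to $(0,\dots,0,cx_0,c^px_1,c^{p^2}x_2,\dots)$. This vector starts with $l$ zeros, and is cut off or padded with zeros to length $j$. Special cases are $V^l$, $[c]$, and the restriction $x|_j$ for $j\leq i$. We write $\bar x=x|_1$.
\item For $x,y\in H^j$, the sum $x+y\in H^j$ is the component of $E(x;t)E(y;t)$ at $t$.
\item For $x\in H^j$, the vector $Fx\in H^j$ is the component of $E(x;s+t)$ at $st^{p-1}$.
\item For $i\geq0$, $x\in H^{i+j}$ and $y\in H^j$, the bracket $[x,y]_i\in H^j$ is the component of $E(x;s)E(y;t)E(x;s)^{-1}$ at $s^{p^i}t$.
\end{itemize}
The last three are computed over $A_j$, $A_{(j,j)}$ and $A_{(i+j,j)}$, respectively. The sum need not be commutative or associative.

\begin{definition}\label{def:DL}
A \emph{Dieudonn\'e--Lie algebra} (of level $n$, over $R$) is a family of sets $M=(M_1,\dots,M_n)$ with operations $0$, $V^l[c]$, $+$, $F$, $[\ ,\ ]_i$ as above, such that:
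\begin{enumerate}
\item $M$ satisfies the identities which these operations satisfy for all associative $R$-algebras;
\item for $0<l<j\leq n$, the map $V^l\colon M_{j-l}\to M_j$ is a bijection onto $\{x: x|_l=0\}$.
\end{enumerate}
It is \emph{$n$-cosmooth} if $M_1$ is a finitely generated projective $R$-module and $M_n\to M_1$ is surjective.
\end{definition}

For a finite locally free group scheme $G$, let $U(G)$ be the Hopf algebra dual to $\OO(G)$. The sets
\[M_j(G)=\{x\in U(G)^j: E(x;t)\text{ is grouplike modulo }t^{p^j}\}\]
form a Dieudonn\'e--Lie algebra $M(G)$ with $M_1(G)=\Lie G$.

\begin{theoremalpha}\label{thm:A}
For every $\Fp$-algebra $R$, the functor $G\mapsto M(G)$ is an equivalence from the category of all $n$-smooth group schemes over $R$, commutative or not, to the category of $n$-cosmooth Dieudonn\'e--Lie algebras.
\end{theoremalpha}

Over a perfect field the hypothesis of $n$-smoothness can be removed too.

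\begin{theoremalpha}\label{thm:B}
If $R$ is a perfect field, then $G\mapsto M(G)$ is an equivalence from the category of all finite group schemes of height at most $n$ to the category of Dieudonn\'e--Lie algebras with $\dim M_1<\infty$.
\end{theoremalpha}

Both theorems remain true when condition (1) is replaced by a \emph{finite} list of identities with scalar parameters, depending only on $p$ and $n$. The list is given in \S\ref{ss:points}, and we prove the theorems in this stronger form.

\begin{remark}
For $n=1$ the operations are $cx$, $x+y$, $x^p$ and $xy-yx$, and Theorem \ref{thm:A} is the classification by restricted Lie algebras. For commutative $G$ the brackets vanish and $M_n(G)=\Hom(G^\vee,W_n)$. We deduce \cite[Theorem A]{KM24} from Theorem \ref{thm:A} in Corollary \ref{cor:KM}.
\end{remark}

\begin{remark}
Theorems \ref{thm:A} and \ref{thm:B} come from a classification of truncated groups of every type over every $R$ (Theorem \ref{thm:truncated}). We do not classify all connected finite locally free groups over a general base, so our results do not contain those of \cite{KM26}. The functor $M$ cannot give such a classification: for $n\geq2$, Theorem \ref{thm:B} fails over every imperfect field (Example \ref{ex:imperfect}).
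\end{remark}

The theory also has a form in terms of structure constants. Let $\Sm^{\mathrm{all},r}_n$ be the stack of all $n$-smooth groups whose Lie algebra has rank $r$. For such a group, a \emph{basis} of $M(G)$ is a lift $e_1,\dots,e_r\in M_n(G)$ of a basis of $\Lie G$.

\begin{theoremalpha}\label{thm:C}
The structure constants of the elements $Fe_a$ and $[e_a,e_b]_i$ identify the functor of pairs $(G,e)$ with a closed subscheme $X_{n,r}$ of affine space of dimension $r\binom{nr+1}{2}$ over $\Fp$, cut out by $r\binom{nr+2}{3}$ equations. The morphism $X_{n,r}\to\Sm_n^{\mathrm{all},r}$ is smooth and surjective, and the commutative groups form a linear subspace $\mathbb A^{nr^2}\subseteq X_{n,r}$.
\end{theoremalpha}

The last assertion recovers the smoothness theorem \cite[Theorem B]{KM24}. Smoothness fails without commutativity, since already $X_{2,1}$ is not reduced (Example \ref{ex:X21}). For the geometry of the case $n=1$, see \cite{Bou22}.

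We now describe the proofs. Essential surjectivity is obtained in \cite{KM24} by lifting to a formal Lie group. That route is closed to us, because a noncommutative $n$-smooth group need not be a Frobenius kernel in any formal Lie group (Example \ref{ex:nolift}). Instead, we first show that the operations above generate all natural operations (Proposition \ref{prop:generation}). Hence $M(G)$ determines the points of $G$ with values in truncated polynomial rings, which gives full faithfulness. Given an abstract $M$, we then construct an enveloping algebra and prove a Poincar\'e--Birkhoff--Witt theorem for it. Only polynomial rings in three variables enter this step, and this is why finitely many identities suffice.

Section \ref{s:prelim} constructs $E$. Sections \ref{s:ff} and \ref{s:image} prove Theorems \ref{thm:A} and \ref{thm:B}. Section \ref{s:comm} treats commutative groups and gives examples, and Section \ref{s:stack} proves Theorem \ref{thm:C}.

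\section{Preliminaries}\label{s:prelim}

\subsection{Notation and conventions}

A \emph{test algebra} is a ring $A=R[t_1,\dots,t_d]/J$, where $J$ is generated by nonconstant monomials and contains every $t_i^{p^n}$. Morphisms are homomorphisms of augmented $R$-algebras. We write $\m_A$ for the augmentation ideal and
\[I_j(A)=\{f\in\m_A:f^{p^j}=0\}=\Hom(A_j,A).\]
Monomials are ordered by total degree and then lexicographically. For a nonconstant monomial $t^\beta\notin J$, let $\ell(\beta)$ be the least $j$ with $t^{p^j\beta}\in J$. Let $\Pi(A)$ be the set of such exponents $\beta$ which are not divisible by $p$. The monomials $t^{p^i\alpha}$ with $\alpha\in\Pi(A)$ and $0\leq i<\ell(\alpha)$ form a basis of $\m_A$. For a finite locally free group $G$, the group $G^0(A)=\ker(G(A)\to G(R))$ consists of the grouplike elements of $1+U(G)\otimes\m_A$.

Let $T$ be a connected graded cocommutative Hopf algebra over $\Fp$ with finite-dimensional graded pieces. We call the degree \emph{weight} and use no Koszul signs. By Borel's theorem \cite[Theorem 7.11]{MM65}, the graded dual $T^*$ is a tensor product of algebras $\Fp[y]$ and $\Fp[y]/(y^{p^e})$ with $y$ homogeneous. The transpose of the $p$th power map of $T^*$ is a Hopf endomorphism $v$ of $T$ which kills primitive elements. A series $\sum Z_at^a$ which is grouplike modulo $t^k$ is the same as a ring homomorphism $T^*\to\Fp[t]/(t^k)$. Therefore, for $a<k$,
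\begin{equation}\label{eq:v}
v(Z_a)=Z_{a/p}\ \text{ if }p\mid a,\qquad v(Z_a)=0\ \text{ otherwise}.
\end{equation}

We use the diamond lemma \cite[Theorem 1.2]{Ber78} in the following form. Fix a well-ordering of the monomials of a free $R$-algebra which is compatible with multiplication. Consider relations $\rho$, each of the form (leading monomial) $-$ (combination of smaller monomials), where no leading monomial contains another. The \emph{reduced} monomials, those containing no leading monomial, span the quotient. They form a basis if and only if the following holds for each overlap $W$ of two leading monomials: the difference of the two one-step reductions of $W$ is a linear combination of elements $D\rho D'$ whose leading monomial is smaller than $W$. Here $D$ and $D'$ are monomials.

\subsection{The noncommutative exponential}

Series like $E$, and factorizations by means of them, go back to Dieudonn\'e and Ditters \cite{Dit72}. Our brackets and Frobenius are $p$-typical versions of operations of Ditters, Shay and Hazewinkel \cite[\S3]{Haz04}. We prove what we need.

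Give $x_i$ weight $p^i$. For $k\leq p^n$, call $Z_0=1,Z_1,\dots,Z_{k-1}\in\Fp\langle x_i:p^i<k\rangle$ \emph{admissible} if $Z_a$ is homogeneous of weight $a$, if $Z_{p^i}=x_i$, and if there is an algebra homomorphism $\Delta$ with $\Delta Z_a=\sum_bZ_b\otimes Z_{a-b}$ for all $a<k$. The free algebra is then a connected graded cocommutative Hopf algebra.

\begin{lemma}\label{lem:extend}
Every admissible sequence extends to one with $k=p^n$. The resulting series $E$ satisfies $E(V^l[c]x;t)=E(x;ct^{p^l})$ over $A_j$, for each operation $V^l[c]\colon H^i\to H^j$.
\end{lemma}

\begin{proof}
We construct $Z_k$. If $k$ is a power of $p$, take a new variable. Otherwise $p^{j-1}<k<p^j$ for some $j$; put $T=\Fp\langle x_0,\dots,x_{j-1}\rangle$. By \eqref{eq:v}, $v(x_i)=x_{i-1}$, so $v(T)$ contains all elements of weight less than $p^{j-1}$. Thus the $p$th power map of $T^*$ is injective in those weights, and each relation $y^{p^e}$ in Borel's theorem has weight at least $p^j>k$. The graded homomorphism $T^*\to\Fp[t]/(t^k)$ therefore lifts to a graded homomorphism to $\Fp[t]/(t^{k+1})$, which defines $Z_k$.

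For vectors of length $n$, the formula follows from \eqref{eq:v} and homogeneity. The general case follows by padding with zeros, since $(ct^{p^l})^{p^i}=0$ in $A_j$.
\end{proof}

For an $R$-algebra $H$, a vector $x\in H^j$ and $f\in I_j(A)$, we obtain $E(x;f)\in1+H\otimes\m_A$. If $H$ is a bialgebra, call $x$ \emph{pure} when $E(x;t)$ is grouplike over $A_j$.

\begin{lemma}\label{lem:factor}
Let $A$ be a test algebra and $g\in1+H\otimes\m_A$.
\begin{enumerate}[(a)]
\item There are unique $x_\alpha\in H^{\ell(\alpha)}$ with $g=\prod_{\alpha\in\Pi(A)}E(x_\alpha;t^\alpha)$. The $i$th coordinate of $x_\alpha$ is the coefficient of $t^{p^i\alpha}$ in $g$, plus a universal polynomial in the coefficients of the proper divisors of that monomial.
\item If $H$ is a bialgebra, then $g$ is grouplike if and only if every $x_\alpha$ is pure.
\end{enumerate}
\end{lemma}

\begin{proof}
The coefficient of $t^{p^i\alpha}$ in the product is $x_{\alpha,i}$ plus a polynomial in the coordinates attached to proper divisors. Solving recursively gives (a).

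For $x\in H^j$ define $x^\Delta\in(H\otimes H)^j$ by $x^\Delta_i=\sum_bZ_b(x)\otimes Z_{p^i-b}(x)$. Admissibility says that $E(x^\Delta;f)=E(x;f)\otimes E(x;f)$. Hence $x$ is pure if and only if $\Delta x=x^\Delta$. We have $\Delta g=\prod E(\Delta x_\alpha;t^\alpha)$ and $g\otimes g=\prod E(x_\alpha^\Delta;t^\alpha)$, so (b) follows from (a) for $H\otimes H$.
\end{proof}

In particular, if $x$ is pure and $x_0=\dots=x_{l-1}=0$, then $x_l$ is primitive. We single out one series by imitating Cartier's definition of a $p$-typical curve.

\begin{proposition}\label{prop:normal}
There is a unique admissible sequence with $k=p^n$ for which the component of $E(x;s+t)$ at $st^{m-1}$ vanishes modulo total degree $p^n$, for every $m>1$ prime to $p$. That is, the $l$th coordinate of this component is zero whenever $mp^l<p^n$.
\end{proposition}

\begin{proof}
Let $k=mp^l<p^n$ and let $\xi_k$ be the coordinate in question. It has weight $k$ and depends only on $Z_1,\dots,Z_k$. Suppose $Z_1,\dots,Z_{k-1}$ have been chosen with the required property, and extend them by Lemma \ref{lem:extend}. The component at $st^{m-1}$ is pure and its coordinates before $\xi_k$ vanish, so $\xi_k$ is primitive. The admissible choices of the $k$th term are the elements $Z_k+\eta$ with $\eta$ primitive of weight $k$. Up to total degree $k$, this change adds $\eta(s+t)^k$ to $E(x;s+t)$, and it alters the factors $E(x_\alpha;s^{\alpha_1}t^{\alpha_2})$ only at $s^k$ and $t^k$. So it adds $\binom{k}{p^l}\eta=m\eta$ to $\xi_k$, and exactly one choice gives $\xi_k=0$.
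\end{proof}

We use this $E$ from now on. By uniqueness, it is compatible with increasing $n$. Factorization commutes with quotients by monomial ideals, so $+$, $F$ and the brackets commute with restriction. For $k<p$ we have $Z_k=x_0^k/k!$, so on $H^1$ the sum is the usual one and $Fx=-x^p/(p-1)!=x^p$. Working modulo $t^2$ gives
\begin{equation}\label{eq:ad}
[x,u]_i=\text{the coefficient of }s^{p^i}\text{ in }E(x;s)\,u\,E(x;s)^{-1}\qquad(x\in H^{i+1},\ u\in H^1).
\end{equation}

\subsection{Bases}

For a bialgebra $H$, let $M_j(H)$ be the set of pure vectors of length $j$. These sets are stable under the operations, by Lemmas \ref{lem:extend} and \ref{lem:factor}. If $V^lz$ is pure of length $j$, then $E(z;t^{p^l})$ is grouplike over $A_j$, so $z$ is pure of length $j-l$. Thus $M(H)$ is a Dieudonn\'e--Lie algebra, and $M_1(H)$ is the module of primitive elements.

\begin{definition}
A \emph{basis of type $\lambda$} of $M$ is a totally ordered family $e_a\in M_{\lambda_a}$ with the following properties. The $\bar e_a$ form a basis of $M_1$, and if $x\in M_j$ and $\bar x=\sum c_a\bar e_a$, then $c_a^{p^{\lambda_a}}=0$ whenever $\lambda_a<j$.
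\end{definition}

For a finitely generated projective module $Q$, let $G_Q$ be the kernel of $\Fr^n$ on the vector group with Lie algebra $Q$.

\begin{lemma}\label{lem:basis}
If $G$ is truncated of type $\lambda$, then $M(G)$ has a basis of type $\lambda$. If $G$ is $n$-smooth, then $G\cong G_{\Lie G}$ as a pointed scheme, and $M(G)$ is $n$-cosmooth.
\end{lemma}

\begin{proof}
In the first case, the $a$th coordinate axis is a point of $G^0(A_{\lambda_a})$. Let $e_a$ be its component at $t$. The $\bar e_a$ are the coordinate tangent vectors. For $x\in M_j(G)$, the point $E(x;t)$ is a homomorphism $A_\lambda\to A_j$ with $t_a\mapsto c_at+\cdots$, so $c_a^{p^{\lambda_a}}=0$ if $\lambda_a<j$.

In the second case, let $I\subset\OO(G)$ be the augmentation ideal and $\omega=I/I^2$. Any linear section $\omega\to I$ induces a surjection $\Sym(\omega)/(f^{p^n}:f\in\omega)\to\OO(G)$ of projective modules of equal rank, hence an isomorphism. So every tangent vector extends to a point of $G^0(A_n)$, whose component at $t$ lifts it to $M_n(G)$.
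\end{proof}

\begin{lemma}\label{lem:expand}
Let $(e_a)$ be a basis of $M(H)$. Every $x\in M_j(H)$ is uniquely a finite sum
\[x=\sum_{l<j}\sum_aV^l[c_{l,a}]e_a,\]
taken in the lexicographic order of $(l,a)$ and bracketed from the left.
\end{lemma}

\begin{proof}
Adding $V^l[c]e_a$ on the right leaves the coordinates before the $l$th unchanged, and adds $c\bar e_a$ to the $l$th. Suppose the terms with first index less than $l$ have been found, and that their sum $y$ agrees with $x$ before the $l$th coordinate. The $c_{l,a}$ must then be the coordinates of $x_l-y_l$ in the basis $(\bar e_a)$. The component of $E(y;t)^{-1}E(x;t)$ at $t$ is pure, and has the form $V^lz$ with $z\in M_{j-l}(H)$ and $\bar z=x_l-y_l$. Hence these coordinates exist, and the operations $V^l[c_{l,a}]\colon M_{\lambda_a}\to M_j$ are defined.
\end{proof}

\section{Full Faithfulness}\label{s:ff}

\subsection{Natural operations}

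A \emph{term} is a formal expression in variables $x^{(1)},\dots,x^{(k)}$ of given lengths $j_1,\dots,j_k$, built from the operations. Let $T$ be the free $\Fp$-algebra on the coordinates $x_i^{(b)}$, with the coproduct for which each $x^{(b)}$ is pure. The next result is an analogue, for vectors of finite length, of the description of the primitives of the Hopf algebra of noncommutative symmetric functions in \cite{Haz04}.

\begin{proposition}\label{prop:generation}
Every pure vector of $T\otimes R$ is the value of a term.
\end{proposition}

\begin{proof}
Write $P(T)$ for the space of primitives. Let $L\subseteq P(T)$ be the smallest subspace which contains the $x_0^{(b)}$ and is stable under $F$ and the maps $[x^{(b)}|_{i+1},-]_i$. By \eqref{eq:ad}, these maps give the adjoint action of the generators $x_i^{(b)}$ of $T$. So $L$ is an $\ad(T)$-stable restricted Lie subalgebra, and it is graded by Jacobson's formula. It generates a normal Hopf subalgebra $K$. The restricted enveloping algebra of $L$ has primitives $L$, so it maps isomorphically onto $K$ and $P(K)=L$ \cite[\S\S3, 6]{MM65}. The kernel of $v$ is the ideal generated by the $x_0^{(b)}$, and it contains $P(T)$. It is therefore the ideal generated by $L$. In the exact sequence \cite[\S4]{MM65}
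\[0\to P(K)\to P(T)\to P(T/\!/K)\]
the last map is thus zero, and $L=P(T)$.

Apply this to $v^{j-1}(T)$, which is free on the $x_i^{(b)}$ with $i\leq j_b-j$. A primitive element $\xi$ of $v^{j-1}(T)$ is built from $0$ and the $x_0^{(b)}$ with $j_b\geq j$, by means of $+$, $F$ and the maps $[x^{(b)}|_{i+1},-]_i$ with $i+j\leq j_b$. Replace $x_0^{(b)}$ by $x^{(b)}|_j$, and replace these maps by $[x^{(b)}|_{i+j},-]_i$. The result is a term of length $j$ whose restriction is $\xi$.

Since $v^n$ kills the augmentation ideal, Borel's theorem gives $T^*=\bigotimes_a\Fp[y_a]/(y_a^{p^{\lambda_a}})$ with $\lambda_a\leq n$. In the basis of $T$ dual to the monomials, the elements $\xi_a$ dual to the $y_a$ form a basis of $P(T)$. Moreover $\xi_a$ is the image under $v^{\lambda_a-1}$ of the element dual to $y_a^{p^{\lambda_a-1}}$. Hence $\xi_a=\bar e_a$ for a term $e_a$ of length $\lambda_a$. A pure vector of $T\otimes R$ of length $j$ defines a ring homomorphism $T^*\to A_j$. As in Lemma \ref{lem:basis}, it follows that $(e_a)$ is a basis of $M(T\otimes R)$. Now apply Lemma \ref{lem:expand}.
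\end{proof}

\subsection{The groups of points and the basic identities}\label{ss:points}

Let $M$ be any family of sets equipped with the operations. For a test algebra $A$, put
\[\Gamma_M(A)=\prod_{\alpha\in\Pi(A)}M_{\ell(\alpha)}.\]
For $M=(H^j)_j$, Lemma \ref{lem:factor} identifies this with the group $1+H\otimes\m_A$. Apply multiplication, inversion, or a morphism $A\to A'$ to elements whose components are independent variables. Those elements are grouplike, so the components of the result are pure. By Proposition \ref{prop:generation} they are values of terms. We fix such terms once and for all. For multiplication and inversion we choose them over $\Fp$. For morphisms, given the two monomial ideals, we choose them over the $\Fp$-algebra which carries the universal morphism, and then specialize.

These terms define a product, an inversion and maps $\Gamma_M(A)\to\Gamma_M(A')$ for every $M$. For $x\in M_j$ and $f\in I_j(A)$, let $x(f)\in\Gamma_M(A)$ be the image of $(x,0,\dots,0)\in\Gamma_M(A_j)$ under $t\mapsto f$. Each of the following statements is a collection of equalities between terms. They hold for $M=(H^j)_j$, where $x(f)=E(x;f)$, so they hold in every Dieudonn\'e--Lie algebra.
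\begin{enumerate}[(B1)]
\item $\Gamma_M$ is a functor to groups, with unit $(0,\dots,0)$. The set $M_1$ is an $R$-module under $+$ and $[c]$, and $x\mapsto\bar x$ is compatible with $+$, $[c]$ and restriction.
\item We have $(x_\alpha)_\alpha=\prod_\alpha x_\alpha(t^\alpha)$ and $(V^l[c]x)(f)=x(cf^{p^l})$. Passing to a quotient by a monomial ideal restricts or omits each component.
\item The elements $x+y$, $Fx$ and $[x,y]_i$ are the components of $x(t)y(t)$, $x(s+t)$ and $x(s)y(t)x(s)^{-1}$ at $t$, $st^{p-1}$ and $s^{p^i}t$, respectively. For $x\in M_j$, the element $x(s+t)$ of $\Gamma_M(R[s,t]/(s,t)^{p^j})$ has component $0$ at $st^{m-1}$ whenever $1<m<p^j$ and $p\nmid m$.
\item Let $t^\beta\in\m_A$ be a monomial with $t^\beta\m_A=0$. Then $\xi\mapsto\xi(t^\beta)$ is a homomorphism from $M_1$ to the center of $\Gamma_M(A)$, and $x(f+ct^\beta)=x(f)\cdot(c\bar x)(t^\beta)$.
\end{enumerate}

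\begin{definition}
The \emph{basic identities} are (B1)--(B4) for test algebras in at most three variables. A \emph{weak Dieudonn\'e--Lie algebra} is a family $M$ with the operations which satisfies the basic identities and condition (2) of Definition \ref{def:DL}.
\end{definition}

There are finitely many such test algebras. So the basic identities form a finite list, in which the scalars and the coefficients of morphisms appear as parameters.

\subsection{The functor is fully faithful}

\begin{theorem}\label{thm:ff}
Let $G$ be truncated or $n$-smooth, and let $G'$ be any finite locally free group scheme. Then $\Hom(G,G')\to\Hom(M(G),M(G'))$ is bijective.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:factor}, $\Gamma_{M(G)}=G^0$ as functors from test algebras to groups, and likewise for $G'$. Suppose $G$ is truncated. Then $G$ and $G\times G$ are spectra of test algebras, so homomorphisms $G\to G'$ are the same as natural homomorphisms $\Gamma_{M(G)}\to\Gamma_{M(G')}$. A homomorphism $\psi\colon G\to G'$ acts componentwise by $M(\psi)$, which gives injectivity. A morphism $M(G)\to M(G')$ commutes with all terms, so applying it componentwise gives a natural homomorphism. This gives surjectivity.

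If $G$ is $n$-smooth, choose $Q$ with $\Lie G\oplus Q$ finite free. By Lemma \ref{lem:basis}, $G$ is a retract of the truncated group $G\times G_Q$, and the assertion passes to retracts.
\end{proof}

\section{Essential Image}\label{s:image}

In \S\S\ref{ss:coord}--\ref{ss:env}, $M$ is a weak Dieudonn\'e--Lie algebra with a finite basis $e_1,\dots,e_r$ of type $\lambda$, and $A$ is a test algebra in at most three variables.

\subsection{Coordinates and collection}\label{ss:coord}

\begin{lemma}\label{lem:coord}
The map $\kappa\colon\prod_aI_{\lambda_a}(A)\to\Gamma_M(A)$, $f\mapsto e_1(f_1)\cdots e_r(f_r)$, is bijective.
\end{lemma}

\begin{proof}
Let $t^\beta$ be a monomial of $\m_A$, with $\beta=p^l\alpha$ and $\alpha\in\Pi(A)$. Let $A_{\leq\beta}$ be the quotient of $A$ by all later monomials, and let $A_{<\beta}=A_{\leq\beta}/(t^\beta)$. By (B4), replacing each $f_a$ by $f_a+c_at^\beta$ multiplies the image of $\kappa(f)$ in $\Gamma_M(A_{\leq\beta})$ by $\xi(t^\beta)$, where $\xi=\sum c_a\bar e_a$. By (B2), $\xi(t^\beta)$ has component $V^l\xi$ at $t^\alpha$, so it is trivial only if $\xi=0$. Taking $t^\beta$ to be the first monomial at which two tuples differ proves injectivity.

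For surjectivity, let $g\in\Gamma_M(A)$ and suppose that $h=\kappa(f)^{-1}g$ is trivial over $A_{<\beta}$. By condition (2), $h_\alpha=V^lz$ with $z\in M_{\ell(\beta)}$, where $\ell$ is computed in $A$. The other components of $h$ vanish over $A_{\leq\beta}$, so the image of $h$ there is $\bar z(t^\beta)$. Write $\bar z=\sum c_a\bar e_a$. The definition of a basis gives $c_at^\beta\in I_{\lambda_a}(A)$. Replacing $f_a$ by $f_a+c_at^\beta$ makes $h$ trivial over $A_{\leq\beta}$, and we conclude by induction on $\beta$.
\end{proof}

For $a\leq b$, the lemma provides unique $\Phi_{ab}^h\in I_{\lambda_h}(A_{(\lambda_a,\lambda_b)})$ such that
\[e_b(t)e_a(s)=\prod_{h=1}^re_h(\Phi_{ab}^h(s,t)).\]
Since $\Gamma_M(R)$ is trivial, $x(0)=1$ for all $x$. Setting $s=0$ or $t=0$ therefore gives
\begin{equation}\label{eq:linear}
\Phi^h_{ab}\equiv\delta_{ha}s+\delta_{hb}t\pmod{st}.
\end{equation}

A \emph{word} over $A$ is a finite string of letters $z_a(f)$ with $0\neq f\in I_{\lambda_a}(A)$. It is \emph{ordered} if the indices strictly increase. A \emph{move} replaces an adjacent pair $z_b(g)z_a(f)$ with $a\leq b$ by $\prod_hz_h(\Phi^h_{ab}(f,g))$, omitting letters with argument zero. Substituting $e_a$ for $z_a$ gives each word a value in $\Gamma_M(A)$, and moves preserve this value.

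\begin{lemma}\label{lem:collect}
Every word can be taken to an ordered word by finitely many moves.
\end{lemma}

\begin{proof}
We use induction on the rank of $A$, the case $A=R$ being trivial. Let $t^\beta$ be the last monomial of $A$, and call a letter \emph{small} if its argument lies in $Rt^\beta$. Reduction modulo $t^\beta$ deletes the small letters. By \eqref{eq:linear}, a move on a pair containing a small letter either transposes the pair or merges it. Such a move does not change the reduced word, and it lowers either the length or, at fixed length, the number of inversions. Apply such moves until none is possible. Then any two non-small letters separated by a nonempty string of small letters have strictly increasing indices. So every move on the reduced word lifts to the word itself, and if the reduced word is ordered then so is the word. By alternating these two steps we lift a sequence of moves which orders the reduced word.
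\end{proof}

\subsection{The enveloping algebra}\label{ss:env}

Let $P$ be the free $R$-algebra on symbols $z_{a,k}$ of weight $k$, for $0<k<p^{\lambda_a}$. Put $z_{a,0}=1$ and $z_a(t)=\sum_kz_{a,k}t^k$, so that words also have values in $P\otimes A$. Let $U$ be the quotient of $P$ by the coefficients of the series
\[\rho_{ab}(s,t)=z_b(t)z_a(s)-\prod_hz_h(\Phi^h_{ab}(s,t))=\sum_{k,l\geq1}\rho_{ab}^{k,l}s^kt^l\qquad(a\leq b).\]

\begin{proposition}\label{prop:PBW}
The monomials $z_{1,k_1}\cdots z_{r,k_r}$ with $0\leq k_a<p^{\lambda_a}$ form an $R$-basis of $U$.
\end{proposition}

\begin{proof}
Order the generators lexicographically by $(a,k)$. Order monomials by weight, then by length, then lexicographically. By \eqref{eq:linear}, up to terms of weight less than $k+l$, the relation $\rho^{k,l}_{ab}$ is $z_{b,l}z_{a,k}-z_{a,k}z_{b,l}$ if $a<b$. If $a=b$ it is $z_{a,l}z_{a,k}-\binom{k+l}{k}z_{a,k+l}$, where the last term is absent when $k+l\geq p^{\lambda_a}$. So its leading monomial is $z_{b,l}z_{a,k}$, and the reduced monomials are those in the statement. The overlaps are the monomials $W=z_{c,m}z_{b,l}z_{a,k}$ with $a\leq b\leq c$.

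Consider the word $z_c(u)z_b(t)z_a(s)$ over $A_{(\lambda_a,\lambda_b,\lambda_c)}$. Let $w$ and $w'$ be obtained from it by a move on the left pair and on the right pair. The coefficients of $s^kt^lu^m$ in $w$ and $w'$ are the two one-step reductions of $W$. By Lemma \ref{lem:collect}, further moves take $w$ and $w'$ to ordered words. These have the same value in $\Gamma_M$, so they coincide by Lemma \ref{lem:coord}. It remains to show that each further move changes the coefficient of $s^kt^lu^m$ by a combination of elements $D\rho D'$ with leading monomial smaller than $W$.

A move on the middle pair of $w_1z_{b'}(g)z_{a'}(f)w_2$ changes the value by $-w_1\rho_{a'b'}(f,g)w_2$. Expand this in terms $D\rho D'$. The leading monomial $W'$ of such a term arises by choosing one summand $z_{h,i}\varphi^i$ from each letter $z_h(\varphi)$ of the current word, in such a way that $s^kt^lu^m$ occurs in the product of the $\varphi^i$. Hence $W'$ has weight at most $k+l+m$, and in case of equality only the linear parts of the arguments $\varphi$ contribute.

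By \eqref{eq:linear}, moves act on the letters with nonzero linear part by transposing or merging them. If a merge of two such letters has occurred, then a monomial $W'$ of weight $k+l+m$ has length at most two. Otherwise there are three such letters, with linear parts $u,t,s$ and indices $c,b,a$, in some order. Then $W'$ arises from $W$ by transpositions of adjacent factors with strictly decreasing indices, and the first move accounts for at least one transposition. In every case $W'<W$, so the diamond lemma applies.
\end{proof}

Give $P$ the coproduct for which each $z_a(t)$ is grouplike. Each $\rho_{ab}$ is a difference of grouplike elements, so $U$ is a bialgebra. By Proposition \ref{prop:PBW}, the grouplike element $z_1(t_1)\cdots z_r(t_r)$ defines an isomorphism of algebras $U^*\cong A_\lambda$. The points of the monoid scheme $G=\Spec U^*$ are products $\prod z_a(f_a)$ with $f_a$ nilpotent, so they are invertible. Thus $G$ is a truncated group scheme of type $\lambda$ with $U(G)=U$.

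\begin{proposition}\label{prop:recover}
There is an isomorphism $M\cong M(G)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:coord}, the rule $\prod e_a(f_a)\mapsto\prod z_a(f_a)$ is a natural bijection $\theta\colon\Gamma_M(A)\to G^0(A)$. It is a homomorphism by Lemma \ref{lem:collect}, since moves preserve values on both sides. For $x\in M_j$, let $\theta x\in U^j$ be the vector of coefficients of $t,t^p,\dots,t^{p^{j-1}}$ in $\theta(x(t))$. Note that $\theta0=0$. We claim that
\begin{equation}\label{eq:pure}
\theta(x(t))=E(\theta x;t)\qquad\text{for all $j$ and all }x\in M_j.
\end{equation}

Suppose this is known modulo $t^k$ for all $j$ and $x$. Fix $x\in M_j$ with $k<p^j$, and let $\xi$ be the coefficient of $t^k$ in the left side minus the right side. If $k$ is a power of $p$, then $\xi=0$ by definition. Otherwise write $k=mp^l$ with $m>1$ prime to $p$. Over $R[s,t]/(s,t)^{p^j}$ we have $x(s+t)=\prod y_\alpha(s^{\alpha_1}t^{\alpha_2})$ with $y_{(1,m-1)}=0$, by (B2) and (B3). Apply $\theta$ and reduce modulo $(s,t)^{k+1}+(s^k,t^k)$. The induction hypothesis gives
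\[E(\theta x;s+t)+\xi\,(s+t)^k=\prod_\alpha E(\theta y_\alpha;s^{\alpha_1}t^{\alpha_2}).\]
Compare the $l$th coordinates of the components at $st^{m-1}$. On the right we get $0$. On the left we get $\binom{k}{p^l}\xi=m\xi$, by Proposition \ref{prop:normal} and Lemma \ref{lem:factor}(a). So $\xi=0$, and \eqref{eq:pure} follows by induction.

By \eqref{eq:pure}, each $\theta x$ is pure. By (B2), the isomorphism $\Gamma_M(A)\to G^0(A)=\Gamma_{M(G)}(A)$ is given componentwise by $x\mapsto\theta x$. Taking $A=A_j$ shows that $M_j\to M_j(G)$ is bijective. These bijections respect the operations, by (B2) and (B3).
\end{proof}

\subsection{The classification}

\begin{theorem}\label{thm:truncated}
For every $\Fp$-algebra $R$, the functor $M$ is an equivalence from truncated group schemes over $R$ to Dieudonn\'e--Lie algebras admitting a finite basis. Groups of type $\lambda$ correspond to algebras with a basis of type $\lambda$. Every weak Dieudonn\'e--Lie algebra with a finite basis is a Dieudonn\'e--Lie algebra.
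\end{theorem}

\begin{proof}
Combine Lemma \ref{lem:basis}, Theorem \ref{thm:ff} and Proposition \ref{prop:recover}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Lemma \ref{lem:basis} and Theorem \ref{thm:ff}, only essential surjectivity remains. Let $M$ be an $n$-cosmooth weak Dieudonn\'e--Lie algebra, and choose $Q$ with $M_1\oplus Q$ finite free. Then $M\times M(G_Q)$ has a basis of type $(n,\dots,n)$, so it is isomorphic to $M(G')$ with $G'$ truncated of that type. The second projection comes from a homomorphism $\pi\colon G'\to G_Q$, which is surjective on Lie algebras. Locally on $\Spec R$, the pullbacks of coordinates on $G_Q$ extend to coordinates on $G'$, by the proof of Lemma \ref{lem:basis}. Hence $G=\ker\pi$ is $n$-smooth. A vector $x\in M_j(G')$ maps to $0$ exactly when $E(x;t)$ is a point of $G$. Therefore $M(G)\cong M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
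Over a perfect field, every finite group scheme of height at most $n$ is truncated \cite[\S14.4]{Wat79}. Over any field, let $M$ be a weak Dieudonn\'e--Lie algebra with $\dim M_1<\infty$. By (B1), the images of the maps $M_j\to M_1$ form a decreasing chain of subspaces. Choose a basis of $M_1$ adapted to this chain, and lift each vector to $M_j$ with $j$ as large as possible. This gives a basis of $M$, so Theorem \ref{thm:truncated} applies.
\end{proof}

\section{The Commutative Case and Examples}\label{s:comm}

\subsection{Comparison with Dieudonn\'e modules}

Let $D_R$ be the Cartier--Dieudonn\'e ring, as in \cite{KM24}. To avoid a clash of notation we write $\sigma$ for its Frobenius element. We use the standard identification $\Hom(W_n,W_j)=D_R/V^jD_R$ for $j\leq n$: each homomorphism is uniquely a finite sum $\sum_{i<j,\,k\geq0}V^i[c_{ik}]\sigma^k$.

\begin{lemma}\label{lem:witt}
For commutative $H$, a triangular change of coordinates defined over $\Fp$ identifies $H^j$ with $W_j(H)$. The operations $+$ and $V^l[c]$ become the usual ones and the brackets vanish. Moreover $F=\gamma\sigma$ for a constant $\gamma\in\mathbb Z/p^n$ with $\gamma\equiv1\pmod p$.
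\end{lemma}

\begin{proof}
Let $X_i$ be the Witt coordinates and $\mathrm{AH}$ the Artin--Hasse series. Then $\prod_i\mathrm{AH}(X_it^{p^i})=\sum Z'_kt^k$ is grouplike over $\OO(W_n)$ modulo $t^{p^n}$, and the elements $x_i=Z'_{p^i}=X_i+\cdots$ are coordinates. Suppose $Z_a(x)=Z'_a$ for $a<k$, where $k$ is not a power of $p$. Then $Z_k(x)-Z'_k$ is primitive of weight $k$. The primitives are spanned by the $X_0^{p^i}$, so this element is zero. Hence
\begin{equation}\label{eq:AH}
E(x;t)=\prod_i\mathrm{AH}(X_it^{p^i}).
\end{equation}
This gives the assertions on $+$, $V^l[c]$ and the brackets. It also shows that taking components is additive, so $F$ is an endomorphism of $W_n$ over $\Fp$. Homogeneity gives $F[c]=[c^p]F$ for an indeterminate $c$. So only the terms $V^i[c_{i,i+1}]\sigma^{i+1}$ occur in $F$, and $F=\gamma\sigma$. Finally $\gamma\equiv1$ because $Fx=x^p$ on $H^1$.
\end{proof}

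Recall from \cite{KM24} that a $D_R$-module $N$ is $n$-cosmooth if $V^nN=0$, the $R$-module $N/VN$ is finitely generated projective, and $\ker V^l=V^{n-l}N$ for $0<l<n$.

\begin{corollary}[{\cite[Theorem A]{KM24}}]\label{cor:KM}
The functor $G\mapsto\Hom(G^\vee,W_n)$ is an equivalence from commutative $n$-smooth group schemes to $n$-cosmooth $D_R$-modules.
\end{corollary}

\begin{proof}
For commutative $G$ we have $U(G)=\OO(G^\vee)$, so $M_j(G)=\Hom(G^\vee,W_j)$ by \eqref{eq:AH}. Suppose $G$ is $n$-smooth. Condition (2) and the surjectivity of $M_n\to M_1$ show by induction that every $M_n\to M_j$ is surjective, with kernel $V^jM_n$. It follows that $M_n(G)$ is an $n$-cosmooth module. By Lemma \ref{lem:witt}, its $D_R$-linear maps to $M_n(G')$ are the same as morphisms $M(G)\to M(G')$, for $G'$ commutative and $n$-smooth. This gives full faithfulness.

Given an $n$-cosmooth module $N$, put $M_j=N/V^jN$. A homomorphism $W_i\to W_j$ is represented by an element $d\in D_R$ with $dV^i\in V^jD_R$, which is unique modulo $V^jD_R$. It therefore induces a map $M_i\to M_j$, compatibly with sums and composites. This defines $V^l[c]$ and $F$ on $M$, and we let the brackets be zero. Over commutative algebras each term is a sum of such homomorphisms applied to its variables. So $M$ satisfies every identity valid for commutative algebras. Condition (2) follows from $\ker V^l=V^{n-l}N$. By Theorem \ref{thm:A}, $M\cong M(G)$ with $G$ an $n$-smooth group. All the groups $G^0(A)=\Gamma_M(A)$ are commutative, and $G\times G$ is a retract of the spectrum of a test algebra. So $G$ is commutative.
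\end{proof}

\subsection{Examples}

\begin{example}\label{ex:nolift}
Let $n\geq3$. On $\Spec\Fp[x]/(x^{p^n})$ put $x*y=x+y+x^{p^{n-1}}y^p$. Then $(x*y)^p=x^p+y^p$, from which associativity follows. This is a noncommutative $n$-smooth group of rank one. One-dimensional formal Lie groups over a field are commutative \cite{Laz54}, so this group is not a Frobenius kernel in a formal Lie group over any field.
\end{example}

\begin{example}\label{ex:imperfect}
Let $R$ be any field and $G$ a finite group scheme of height at most $n$. The proof of Theorem \ref{thm:B} shows that $M(G)\cong M(G')$ for a truncated group $G'$. So $M$ is not fully faithful on any class which strictly contains the truncated groups.

If $n\geq2$ and $a\in R$ is not a $p$th power, the subgroup of $\mathbb G_a^2$ defined by $x^{p^2}=0$ and $y^p=ax^p$ is not truncated. Indeed, it would have type $(2,1)$, so some $f$ in its augmentation ideal with nonzero linear part $bx+cy$ would satisfy $f^p=0$. But $f^p\equiv(b^p+ac^p)x^p$ modulo $x^{2p}$, and $b^p+ac^p\neq0$.
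\end{example}

\section{Structure Equations and the Moduli Stack}\label{s:stack}

Put $N=nr$. Let $T$ be the free $R$-algebra on the $N$ coordinates $e_{a,i}$ of pure vectors $e_1,\dots,e_r$ of length $n$. Consider the vectors
\begin{equation}\label{eq:basic}
Fe_a\in M_n(T),\qquad[e_a,e_b|_{n-i}]_i\in M_{n-i}(T)\quad(0\leq i<n,\text{ with }a<b\text{ if }i=0).
\end{equation}
To the $j$th coordinate of these vectors we attach the \emph{symbol} $e_{a,j}^p$ or $[e_{a,i+j},e_{b,j}]$, respectively. Each coordinate is homogeneous of the same weight as its symbol. The symbols are the $p$th powers of the generators and, up to sign, the commutators of pairs of distinct generators. There are $\binom{N+1}{2}$ of them.

\begin{lemma}\label{lem:symbol}
Each coordinate of a vector \eqref{eq:basic} is congruent to its symbol modulo the ideal generated by the symbols of smaller weight. For brackets, the commutators of smaller weight suffice.
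\end{lemma}

\begin{proof}
Modulo commutators of smaller weight and modulo $(s^{p^{i+j}+1},t^{p^j+1})$, we have
\[E(e_a;s)E(e_b;t)E(e_a;s)^{-1}=E(e_b;t)+[e_{a,i+j},e_{b,j}]\,s^{p^{i+j}}t^{p^j}.\]
Lemma \ref{lem:factor}(a) gives the claim for brackets. The $j$th coordinate of $Fe_a$ involves only $e_{a,0},\dots,e_{a,j}$, whose commutators have weight less than $p^{j+1}$. Modulo these commutators and the earlier $p$th powers, Lemma \ref{lem:witt} gives $Fe_a|_{j+1}=\gamma\cdot(0,\dots,0,e_{a,j}^p)=(0,\dots,0,e_{a,j}^p)$.
\end{proof}

A system $c$ of \emph{structure constants} prescribes an expansion $\sum_l\sum_hV^l[c_{l,h}]e_h$ for each vector \eqref{eq:basic}. It consists of $r\binom{N+1}{2}$ elements of $R$. By Lemma \ref{lem:expand}, an $n$-smooth group with a basis determines such a system. Let $U_c$ be the quotient of $T$ by the relations $\rho=x_j-y_j$, where $x$ is a vector \eqref{eq:basic} and $y$ is its prescribed expansion.

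\begin{proof}[Proof of Theorem \ref{thm:C}]
Give each relation the weight of its symbol, and let $\mathcal R_w$ be the span of the elements $D\rho D'$ of total weight at most $w$. The coordinate $y_j$ has weight at most $p^j$, which is less than the weight of $x_j$. Since $x$ and $y$ are pure,
\[\Delta(x_j-y_j)=\sum_b\bigl(Z_b(x)\otimes Z_{p^j-b}(x)-Z_b(y)\otimes Z_{p^j-b}(y)\bigr).\]
It follows that
\begin{equation}\label{eq:coideal}
\Delta\mathcal R_w\subseteq\sum_k\bigl(\mathcal R_k\otimes T_{\leq w-k}+T_{\leq w-k}\otimes\mathcal R_k\bigr).
\end{equation}
In particular $U_c$ is a bialgebra. By Lemma \ref{lem:symbol} and induction on weight, we may replace each relation by one of the form (symbol) $+$ (terms of smaller weight) without changing any $\mathcal R_w$.

Order the generators, and order monomials by weight and then lexicographically. The reduced monomials are the ordered ones with all exponents less than $p$. By \eqref{eq:AH}, $Z_k(x)\equiv\prod_ix_i^{k_i}/k_i!$ modulo commutators and $p$th powers, where the $k_i$ are the digits of $k$ in base $p$. So in $U_c$ the coefficients of
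\[g=E(e_1;t_1)\cdots E(e_r;t_r)\]
are related to the reduced monomials by an invertible matrix which is triangular for the weight.

\emph{Step 1: pairs $(G,e)$ correspond to the systems $c$ for which the reduced monomials are a basis of $U_c$.} If they are a basis, then $g$ identifies $U_c^*$ with $A_{(n,\dots,n)}$. As in \S\ref{ss:env}, $\Spec U_c^*$ is then an $n$-smooth group, with basis $e$ and structure constants $c$. Conversely, let $(G,e)$ have structure constants $c$. The point $g$ defines a map $\OO(G)\to A_{(n,\dots,n)}$ which is bijective on cotangent spaces, hence bijective. So the homomorphism $U_c\to U(G)$ takes a spanning family to a basis. That family is therefore a basis, and $U_c\cong U(G)$.

\emph{Step 2: the equations.} The overlaps are $yy'y''$, $y^py'$ and $yy'^p$ for generators $y>y'>y''$, together with $y^{p+k}$ for $0<k<p$. Among the last it suffices to treat $k=1$, since $[\rho,y^k]=\sum_iy^i[\rho,y]y^{k-1-i}$. This leaves
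\[\binom N3+2\binom N2+N=\binom{N+2}{3}\]
overlaps $W$. For each, reduce the difference of the two one-step reductions to a combination $\delta_W$ of reduced monomials. We do this once and for all, with indeterminate structure constants. If $W$ has weight $w$, then $\delta_W\in\mathcal R_w$. Also $\delta_W\in T_{\leq w-1}$, because its part of weight $w$ is computed in the commutative ring $R[e_{a,i}]/(e_{a,i}^p)$. By the diamond lemma, the condition of Step 1 holds if and only if all $\delta_W$ vanish.

Define $X_{n,r}$ by the vanishing of the coefficients of $e_{1,0},\dots,e_{r,0}$ in each $\delta_W$. We show by induction on $w$ that these $r\binom{N+2}{3}$ equations force $\delta_W=0$. Suppose this is known for overlaps of weight less than $w$. The proof of the diamond lemma is an induction on monomials, so it shows that $C=T_{\leq w-1}/\mathcal R_{w-1}$ is free on the reduced monomials of weight less than $w$. By \eqref{eq:coideal}, $C$ is a coalgebra, and $g$ identifies its dual with $A_{(n,\dots,n)}/\m^w$. Its primitive elements are therefore spanned by the $e_{a,0}$. Now let $W$ have weight $w$. Projecting \eqref{eq:coideal} to the augmentation ideal in both factors removes the terms with $k=w$. Hence $\delta_W$ is primitive in $C$, and so it vanishes.

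\emph{Step 3: the chart.} Let $G$ be $n$-smooth of rank $r$. Zariski locally $M(G)$ has a basis. Lemma \ref{lem:expand} then shows that the functor of all bases is represented by $\mathrm{GL}_r\times\mathbb A^{(n-1)r^2}$. So $X_{n,r}\to\Sm_n^{\mathrm{all},r}$ is smooth and surjective.

If $G$ is commutative, the constants of the brackets vanish. Conversely, suppose they vanish, and let the $nr^2$ constants of $F$ be arbitrary. By Lemma \ref{lem:symbol}, the bracket relations say exactly that the generators commute. Thus $U_c$ is the quotient of the polynomial ring $R[e_{a,i}]$ by one relation $y^p+(\text{terms of smaller weight})$ for each generator $y$. Such a quotient is free on the reduced monomials. So $c\in X_{n,r}(R)$, and the corresponding group is commutative.
\end{proof}

\begin{remark}
Theorem \ref{thm:C} gives a smooth cover of the stack of commutative $n$-smooth groups of rank $r$ by $\mathbb A^{nr^2}$. Since $F$ commutes with restriction, the truncation $G\mapsto\ker(\Fr^n)$ is covered by the projection $\mathbb A^{(n+1)r^2}\to\mathbb A^{nr^2}$. Hence these stacks are smooth and truncation is smooth and surjective, which is \cite[Theorem B]{KM24}.
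\end{remark}

\begin{example}\label{ex:X21}
Let $n=2$ and $r=1$, and write $e_1=(x,y)$. Then $x$ is primitive and
\[\Delta y=y\otimes1+1\otimes y+\omega,\qquad\omega=\sum_{0<i<p}\frac{x^i}{i!}\otimes\frac{x^{p-i}}{(p-i)!}.\]
The elements $x^p$ and $yx-xy$ of $U(G)$ are primitive, so $x^p=ax$ and $yx-xy=cx$ for scalars $a$ and $c$. It follows that $\omega$ commutes with $y\otimes1+1\otimes y$ and that $\omega^p=a^p\omega$. So $y^p-a^py$ is primitive, say equal to $bx$. Conversely, these three relations define a bialgebra for any $a,b,c$. The overlaps $yx^p$, $y^px$ and $y^{p+1}$ give $ac=0$, $c^p=a^pc$ and $bc=0$, and $x^{p+1}$ gives no condition. Therefore
\[X_{2,1}\cong\Spec\Fp[a,b,c]/(ac,\,bc,\,c^p).\]
This is the plane of commutative groups with an embedded point at $\alpha_{p^2}$.
\end{example}

\begin{thebibliography}{GLM92}

\bibitem[Ber78]{Ber78} G. M. Bergman, \emph{The diamond lemma for ring theory}, Adv. Math. 29 (1978), 178--218.

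\bibitem[Bou22]{Bou22} A. Bouillet, \emph{Moduli of Lie $p$-algebras}, arXiv:2205.00737.

\bibitem[BM19]{BM19} L. Brantner and A. Mathew, \emph{Deformation theory and partition Lie algebras}, arXiv:1904.07352.

\bibitem[Dit72]{Dit72} E. J. Ditters, \emph{Curves and formal (co)groups}, Invent. Math. 17 (1972), 1--20.

\bibitem[GLM92]{GLM92} P. Goerss, J. Lannes and F. Morel, \emph{Vecteurs de Witt non commutatifs et repr\'esentabilit\'e de l'homologie modulo $p$}, Invent. Math. 108 (1992), 163--227.

\bibitem[Haz04]{Haz04} M. Hazewinkel, \emph{The primitives of the Hopf algebra of noncommutative symmetric functions}, arXiv:math/0410365.

\bibitem[KM24]{KM24} C. Kothari and J. Mundinger, \emph{Dieudonn\'e theory for $n$-smooth group schemes}, arXiv:2408.15333.

\bibitem[KM26]{KM26} C. Kothari and J. Mundinger, \emph{Cartier--Dieudonn\'e theory of connected group schemes}, arXiv:2609.30586.

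\bibitem[Laz54]{Laz54} M. Lazard, \emph{La non-existence des groupes de Lie formels non ab\'eliens \`a un param\`etre}, C. R. Acad. Sci. Paris 239 (1954), 942--945.

\bibitem[MM25]{MM25} K. Madapusi and S. Mondal, \emph{Perfect $F$-gauges and finite flat group schemes}, arXiv:2509.01573.

\bibitem[MM65]{MM65} J. W. Milnor and J. C. Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. 81 (1965), 211--264.

\bibitem[New74]{New74} K. Newman, \emph{The structure of free irreducible, cocommutative Hopf algebras}, J. Algebra 29 (1974), 1--26.

\bibitem[SGA3]{SGA3} M. Demazure and A. Grothendieck (eds.), \emph{Sch\'emas en groupes I}, Lecture Notes in Math. 151, Springer, 1970.

\bibitem[Swe67]{Swe67} M. E. Sweedler, \emph{Hopf algebras with one grouplike element}, Trans. Amer. Math. Soc. 127 (1967), 515--526.

\bibitem[Wat79]{Wat79} W. C. Waterhouse, \emph{Introduction to affine group schemes}, Graduate Texts in Math. 66, Springer, 1979.

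\end{thebibliography}

\end{document}
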